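\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\db}{\overline{\partial}}

\begin{document}

\title[Holomorphic systems and curves in parallelizable manifolds]{Properness
of monodromy for holomorphic systems and curves in complex parallelizable
manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H60, 34M56, 32G15, 32M10, 14H51}

\keywords{Holomorphic connection, monodromy, isomonodromy, parallelizable
manifold, Donaldson functional, Petri condition}


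\begin{abstract}
Let ${\mathcal S}_g(r)$ be the space of pairs $(X,\,\rho)$, where $X$ is a marked
compact Riemann surface of genus $g\geq 2$ and $\rho$ is the monodromy of a
holomorphic connection on the trivial bundle of rank $r$ over $X$. We study
whether a limit of such pairs is again in ${\mathcal S}_g(r)$. This is shown to
hold when $\rho$ is fixed and $X$ moves. As a consequence, for any complex Lie
group $G$ and discrete subgroup $\Gamma$, the holomorphic curves in
$\Gamma\backslash G$ in a given homotopy class, taken up to translation, form a
closed analytic subset of Teichm\"uller space. They satisfy a compactness theorem
in which no bound on the area is assumed. When $X$ and $\rho$ both move, we prove
for ${\rm SL}(2,{\mathbb C})$ that properness fails precisely over the Riemann
surfaces that violate the Petri condition for pencils. In particular, it holds
over the entire Teichm\"uller space if and only if $g=2$.
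\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

Let $\Sigma$ be a closed oriented surface of genus $g\,\geq\, 2$, with fundamental
group $\Pi$ and Teichm\"uller space ${\mathcal T}_g$. A \textit{holomorphic
system} of rank $r$ on $X\,\in\,{\mathcal T}_g$ is a holomorphic connection $d+A$
on the trivial vector bundle ${\mathcal O}^{\oplus r}_X$, so that
$A\,\in\, H^0(X,\,K_X)\otimes\mathfrak{gl}(r,{\mathbb C})$. Set
${\mathcal R}(r)\,:=\,{\rm Hom}(\Pi,\,{\rm GL}(r,{\mathbb C}))$, and let
$$
{\mathcal S}_g(r)\,\subset\,{\mathcal T}_g\times{\mathcal R}(r)
$$
be the locus of all $(X,\,\rho)$ for which $\rho$ is the monodromy of a
holomorphic system on $X$. The pair determines $A$ up to conjugation by a
constant matrix. Hence it determines the quadratic differential
$$
Q(X,\,\rho)\,:=\,\tr(A^2)\,\in\, H^0(X,\,K^2_X)\,=\,T^*_X{\mathcal T}_g\, .
$$

Holomorphic systems describe the compact curves in the quotients
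$\Gamma\backslash G$ of complex Lie groups by discrete subgroups. By a theorem of
Wang, every compact complex parallelizable manifold is such a quotient \cite{Wa}.
The question of curves in $\Gamma\backslash{\rm SL}(2,{\mathbb C})$, considered by
Ghys \cite{Gh}, has led to a study of the monodromy of holomorphic systems on a
moving Riemann surface. For irreducible $\mathfrak{sl}(2,{\mathbb C})$--systems,
the monodromy map is a local biholomorphism in genus two \cite{CDHL}, and it is
generically immersive in every genus \cite{BD}. Curves of higher genus in compact
quotients of ${\rm SL}(2,{\mathbb C})$ were constructed in \cite{BDHH}.

The problem considered here is that of properness. The subset ${\mathcal S}_g(r)$
is locally closed. So the map that records the Riemann surface and the monodromy
of a system is proper exactly where ${\mathcal S}_g(r)$ is closed. For projective
structures, properness of the monodromy map is well known \cite{GKM}, \cite{Ta}.
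In that case the underlying vector bundle is as unstable as possible, which is a
closed condition. Triviality of a vector bundle is not a closed condition. For
logarithmic connections it is not closed even when the monodromy is fixed: on
${\mathbb C}{\mathbb P}^1$ it is lost along the Malgrange divisor, where the
solutions of the Schlesinger equations have poles \cite{Ma}.

Our first result says in particular that holomorphic systems have no such poles
(see Theorem \ref{thm1}):

\begin{theorem}\label{thm-i1}
Let $(X_n,\,\rho_n)\,\in\,{\mathcal S}_g(r)$ be a sequence converging to
$(X,\,\rho)\,\in\,{\mathcal T}_g\times{\mathcal R}(r)$. Then
$(X,\,\rho)\,\in\,{\mathcal S}_g(r)$ in each of the following cases:
\begin{enumerate}
\item $\rho_n\,=\,\rho$ for all $n$;

\item the sequence $Q(X_n,\,\rho_n)$ is bounded;

\item $X_n\,=\,X$ for all $n$.
\end{enumerate}
\end{theorem}

The new statements are (1) and (2). Statement (3) is the case of the trivial
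bundle in the closedness problem of Simpson \cite{Si}, which concerns a fixed
Riemann surface. Simpson's conjecture was treated in rank two by Dimakis and
Schulz \cite{DS}, and in arbitrary rank by Hu \cite{Hu}. The proof in \cite{Hu},
which is the closest earlier work, uses a holomorphic connection on the
determinant line bundle. The principle that connections on vector bundles produce
connections on the determinant line bundle, also in the directions in which the
Riemann surface moves, is found in \cite{BHR}; related variational formulas are
in \cite{Fa}. We use a metric form of this principle, which is proved directly in
Proposition \ref{prop1}.

Now let $G$ be a connected complex Lie group and $\Gamma\,\subset\, G$ a discrete
subgroup. The group $G$ acts on $M\,=\,\Gamma\backslash G$ by right translations.
If $M$ is compact and $G$ is not abelian, then $M$ is not K\"ahler \cite{Wa}.
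The area of a holomorphic curve in $M$ is then not a topological invariant, and
so the area bound needed in the compactness theorems of Bishop and Gromov is not
available. Theorem \ref{thm-i1}(1) supplies this bound (see Theorem \ref{thm2}):

\begin{theorem}\label{thm-i2}
Fix a homotopy class of maps $\Sigma\,\longrightarrow\, M$.
\begin{enumerate}
\item The marked Riemann surfaces admitting a holomorphic map to $M$ in this
class form a closed analytic subset of ${\mathcal T}_g$. On each of them the map
is unique up to translation.

\item Let $\varphi_n\,:\,X_n\,\longrightarrow\, M$ be holomorphic maps in this
class, with $X_n$ converging to $X$ in ${\mathcal T}_g$. Then suitable translates
of the $\varphi_n$ converge to a holomorphic map $X\,\longrightarrow\, M$. In
particular, these translates have bounded area.
\end{enumerate}
\end{theorem}

In view of (1) and (3) in Theorem \ref{thm-i1}, one might expect
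${\mathcal S}_g(r)$ to be closed. This is false, and for
${\rm SL}(2,{\mathbb C})$ we determine where it fails. Let
${\mathcal S}'_g\,\subset\,{\mathcal S}_g(2)$ be the locus where $\rho$ takes
values in ${\rm SL}(2,{\mathbb C})$. The answer is as follows (see Theorem
\ref{thm3} and Corollary \ref{cor2}):

\begin{theorem}\label{thm-i3}
For $X\,\in\,{\mathcal T}_g$, the following two statements are equivalent:
\begin{enumerate}
\item There is a $\rho$ such that $(X,\,\rho)$ lies in the closure of
${\mathcal S}'_g$ but not in ${\mathcal S}'_g$.

\item There is a line bundle $L$ on $X$ with $h^0(L)\,\geq\, 2$ and
$h^0(K_X\otimes L^{-2})\,\geq\, 1$.
\end{enumerate}
Any $\rho$ as in (1) is irreducible. The subset ${\mathcal S}'_g$ is closed if and
only if $g\,=\,2$.
\end{theorem}

The limits in Theorem \ref{thm-i3} are constructed explicitly. Among them are the
monodromies of all projective structures on a hyperelliptic Riemann surface of
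genus three (see Corollary \ref{cor3}).

We do not determine the dimension of the analytic set in Theorem \ref{thm-i2}. In
particular, the rigidity of curves in $\Gamma\backslash{\rm SL}(2,{\mathbb C})$ is
left open (see Question \ref{qu}).

\section{Families of holomorphic systems}\label{sec2}

\subsection{The locus of trivial bundles}

\begin{lemma}\label{lem1}
Let $E$ be a holomorphic vector bundle of rank $r$ and degree zero on a compact
connected Riemann surface, with $h^0(E)\,\geq\, r$. Then the following are
equivalent: $E$ is trivial; $E$ is semistable; no nonzero holomorphic section of
$E$ has a zero.
\end{lemma}

\begin{proof}
A trivial bundle is semistable. A nonzero section with a zero generates a line
subbundle of positive degree, so a semistable $E$ has no such section. If there
is no such section, then any $r$ linearly independent sections are linearly
independent at every point.
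\end{proof}

Let $f\,:\,{\mathcal X}\,\longrightarrow\, S$ be a holomorphic family of compact
connected Riemann surfaces of genus $g$ over a reduced complex space $S$. Its
fibers will be denoted by $X_s$, and its relative canonical bundle by $K_f$. Take
a holomorphic vector bundle $\mathcal E$ of rank $r$ on $\mathcal X$ with a
relative holomorphic connection
\begin{equation}\label{e1}
\nabla\,:\,{\mathcal E}\,\longrightarrow\,{\mathcal E}\otimes K_f\, .
\end{equation}
Each $E_s\,:=\,{\mathcal E}\big\vert_{X_s}$ has degree zero. Define
\begin{equation}\label{e2}
S^0\,:=\,\{s\,\in\, S\ \mid\ E_s \text{ is holomorphically trivial}\}\, .
\end{equation}

We write $\Delta$ for a disk around $0\,\in\,\mathbb C$, with coordinate $t$, and
set $\Delta^*\,=\,\Delta\setminus\{0\}$. The disk will be shrunk whenever needed.
Recall the curve selection lemma: if $S_1,\,S_2$ are closed analytic subsets of a
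complex space, then the closure of $S_1\setminus S_2$ is analytic, and each of
its points is the image of $0$ under a holomorphic map from $\Delta$ that takes
$\Delta^*$ into $S_1\setminus S_2$.

\begin{lemma}\label{lem2}
The subset $S^0$ is the difference of two closed analytic subsets of $S$. Locally
over $S^0$, with its reduced structure, the vector bundle $\mathcal E$ is trivial.
\end{lemma}

\begin{proof}
By semicontinuity, $S_1\,=\,\{s\,\mid\, h^0(E_s)\geq r\}$ is closed analytic, and
so is
$$
\{x\,\in\,{\mathcal X}\ \mid\ H^0(X_{f(x)},\,E_{f(x)}(-x))\,\neq\, 0\}\, .
$$
The image $S_2$ of the latter under the proper map $f$ is closed analytic. Lemma
\ref{lem1} gives $S^0\,=\,S_1\setminus S_2$. Over $S^0$ we have $h^0(E_s)\,=\,r$.
So by Grauert's theorem the direct image of the restriction of $\mathcal E$ is
locally free and commutes with base change. A local basis of it trivializes
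$\mathcal E$.
\end{proof}

In a trivialization as in Lemma \ref{lem2}, write $\nabla\,=\,d+A$. Then
\begin{equation}\label{e3}
Q\,:=\,\tr(A^2)
\end{equation}
is independent of the trivialization. It is a holomorphic section over $S^0$ of
the vector bundle $f_*K^2_f$.

\begin{lemma}\label{lem3}
Let $s_n\,\in\, S^0$ converge to $s\,\in\, S$, with $Q(s_n)$ bounded. Then there is
a holomorphic map $c\,:\,\Delta\,\longrightarrow\, S$ such that $c(0)\,=\,s$,
$c(\Delta^*)\,\subset\, S^0$, and $Q\circ c$ is bounded on $\Delta^*$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $Q(s_n)$ converges to some $q$, and
that all $s_n$ lie in one local irreducible component at $s$ of the closure of
$S^0$. Replace $S$ by a small irreducible Stein representative of this component;
now $S^0$ is dense in $S$. Each $\det E_{s'}$, $s'\,\in\, S$, has degree zero and
has a nonzero section, so it is trivial. Hence we may assume that
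$\det{\mathcal E}$ is trivial.

Since $f_*{\mathcal E}$ is coherent and $S$ is Stein, there are sections
$\sigma_1,\,\ldots,\,\sigma_r$ of $\mathcal E$ that form a frame over at least one
fiber. Their determinant is a nonzero holomorphic function $\delta$ on $S$. By
Cramer's rule, $\delta^2Q$ extends from $\{\delta\neq 0\}$ to a holomorphic
section $Q'$ over $S$. Thus the graph of $Q$ over $\{\delta\neq 0\}$ is
$$
\{(s',\,q')\ \mid\ \delta(s')^2q'\,=\,Q'(s')\}\,\setminus\,\{\delta=0\}\, .
$$
It is dense in the graph of $Q$ over $S^0$, so $(s,\,q)$ lies in its closure. Now
apply the curve selection lemma to it.
\end{proof}

\subsection{The universal family}\label{sec2.2}

Let ${\mathcal C}\,\longrightarrow\,{\mathcal T}_g$ be the universal curve. Using
the marking, identify $\Pi$ with the deck group of the universal cover
$\widetilde{\mathcal C}\,\longrightarrow\,{\mathcal C}$. The quotient of
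$\widetilde{\mathcal C}\times{\mathcal R}(r)\times{\mathbb C}^r$ by the action
$$
\gamma\cdot(x,\,\rho,\,v)\,=\,(\gamma x,\,\rho,\,\rho(\gamma)v)\, ,\ \ \
\gamma\,\in\,\Pi\, ,
$$
is a holomorphic vector bundle on ${\mathcal C}\times{\mathcal R}(r)$. It has a
flat holomorphic connection along $\mathcal C$, and hence a relative connection
over ${\mathcal T}_g\times{\mathcal R}(r)$. Its restriction over $(X,\,\rho)$ will
be denoted by $E_{X,\rho}$.

For this family, the subset in \eqref{e2} is ${\mathcal S}_g(r)$, and the section
in \eqref{e3} is $Q(X,\,\rho)$. In particular, ${\mathcal S}_g(r)$ is locally
closed by Lemma \ref{lem2}.

\section{The Donaldson functional on a moving Riemann surface}\label{sec3}

\subsection{The Donaldson functional}

Let $E$ be a holomorphic vector bundle of degree zero on a compact Riemann
surface $X$. Join two Hermitian metrics $h_0,\,h_1$ on $E$ by a smooth path
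$h_\tau$, and let $F_\tau$ be the curvature of the Chern connection of $h_\tau$.
The Donaldson functional is
\begin{equation}\label{e4}
{\mathcal D}(h_0,\,h_1)\,:=\,\sqrt{-1}\int_0^1\!\!\int_X
\tr(h^{-1}_\tau\dot{h}_\tau\, F_\tau)\,d\tau\, .
\end{equation}
We need the following standard properties (see \cite{Do},
\cite[Chapter VI]{Ko}):
\begin{itemize}
\item[(D1)] ${\mathcal D}(h_0,\,h_1)$ is independent of the path, and hence
${\mathcal D}(h_0,\,h_2)\,=\,{\mathcal D}(h_0,\,h_1)+{\mathcal D}(h_1,\,h_2)$.

\item[(D2)] If $h_0$ is flat, then ${\mathcal D}(h_0,\,h)\,\geq\, 0$ for all $h$.

\item[(D3)] If ${\mathcal D}(h_0,\,\cdot\,)$ is bounded below, then $E$ is
semistable.
\end{itemize}
To see (D3), let $p$ be the $h_0$--orthogonal projection onto a subbundle $W$, and
set $h_\tau\,=\,h_0e^{-\tau p}$. Then $p$ is also the $h_\tau$--orthogonal
projection. So the Chern--Weil formula for a subbundle gives
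$$
\frac{d}{d\tau}{\mathcal D}(h_0,\,h_\tau)\,=\,-\sqrt{-1}\int_X\tr(pF_\tau)
\,\leq\,-2\pi\cdot{\rm degree}(W)\, .
$$

\subsection{A variational formula}\label{sec3.2}

Take $(f,\,{\mathcal E},\,\nabla)$ as in \eqref{e1} with $S\,=\,\Delta$, and assume
that $E_t$ is trivial for all $t\,\neq\, 0$. The sheaf $f_*{\mathcal E}$ is
torsionfree, hence free of rank $r$. Fix a basis
\begin{equation}\label{e5}
\sigma_1,\,\ldots,\,\sigma_r
\end{equation}
of it. This is a frame of $\mathcal E$ over
${\mathcal X}^*\,:=\,f^{-1}(\Delta^*)$. A section vanishing on $X_0$ is divisible
by $t$, so the $\sigma_i\big\vert_{X_0}$ are linearly independent elements of
$H^0(X_0,\,E_0)$.

Choose a $C^\infty$ vector field $v$ of type $(1,0)$ on $\mathcal X$ that lifts
$\partial/\partial t$. In holomorphic coordinates $(z,\,t)$, write
$v\,=\,\partial/\partial t+\nu\,\partial/\partial z$ and $A\,=\,\alpha\, dz$, where
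$d+A$ is the expression of $\nabla$ in the frame \eqref{e5}. The Kodaira--Spencer
class $\xi_t\,\in\, H^1(X_t,\,TX_t)$ is represented by the restriction of $\db v$.
We normalize its pairing with $Q(t)$ as
\begin{equation}\label{e6}
\langle Q(t),\,\xi_t\rangle\,:=\,\int_{X_t}\tr(\alpha^2)\,
\frac{\partial\nu}{\partial\overline{z}}\,dz\wedge d\overline{z}\, ,\ \ \
t\,\in\,\Delta^*\, .
\end{equation}

Using a partition of unity, choose a $C^\infty$ connection $\widetilde\nabla$ on
$\mathcal E$ over the whole of $\mathcal X$ such that
\begin{itemize}
\item its $(0,1)$--part is the Dolbeault operator of $\mathcal E$, and

\item its restriction to each fiber is the connection given by $\nabla$.
\end{itemize}
The matrix $\mathcal A$ of $\widetilde\nabla$ in the frame \eqref{e5} is a
$(1,0)$--form on ${\mathcal X}^*$. Locally,
$$
{\mathcal A}\,=\,\alpha\,dz+B\,dt\, ,
$$
with $\alpha$ holomorphic and $B$ smooth.

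Integration along the fibers will be denoted by $\int_f$. It commutes with
$\partial$ and $\db$, and it lowers the type by $(1,1)$. Therefore,
\begin{equation}\label{e7}
\int_f\db\eta\,=\,0\ \ \text{ for every form $\eta$ of type $(2,0)$.}
\end{equation}

\begin{lemma}\label{lem4}
Over $\Delta^*$,
$$
\int_f\tr({\mathcal A}\wedge\db{\mathcal A})\,=\,
-\langle Q(t),\,\xi_t\rangle\,dt\, .
$$
If $\nabla$ is induced by a holomorphic connection on $\mathcal E$ over
$\mathcal X$, then $\langle Q(t),\,\xi_t\rangle\,=\,0$.
\end{lemma}

\begin{proof}
Since $\alpha$ is holomorphic, we have $\db{\mathcal A}\,=\,\db B\wedge dt$. So the
left-hand side equals
$$
\Big(\int_{X_t}\tr\Big(\alpha\,\frac{\partial B}{\partial\overline{z}}\Big)\,
dz\wedge d\overline{z}\Big)\,dt\, .
$$
The matrix valued function $b\,:=\,{\mathcal A}(v)\,=\,B+\nu\alpha$ is globally
defined. By Stokes' theorem,
$$
0\,=\,\int_{X_t}\tr(A\wedge\db b)\,=\,
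\int_{X_t}\tr\Big(\alpha\,\frac{\partial B}{\partial\overline{z}}\Big)\,
dz\wedge d\overline{z}+\langle Q(t),\,\xi_t\rangle\, .
$$
This proves the formula. For the second statement, take $\widetilde\nabla$ to be
the given holomorphic connection; then $\db{\mathcal A}\,=\,0$.
\end{proof}

Fix a $C^\infty$ Hermitian metric $H$ on $\mathcal E$ over $\mathcal X$. Let $I$ be
the flat metric over ${\mathcal X}^*$ for which the frame \eqref{e5} is
orthonormal. Define the smooth real valued function
\begin{equation}\label{e8}
m(t)\,:=\,{\mathcal D}\big(I\big\vert_{X_t},\,H\big\vert_{X_t}\big)\, ,\ \ \
t\,\in\,\Delta^*\, .
\end{equation}

\begin{proposition}\label{prop1}
The function
$$
2\,\frac{\partial m}{\partial t}+\sqrt{-1}\,\langle Q(t),\,\xi_t\rangle
$$
on $\Delta^*$ extends to a $C^\infty$ function on $\Delta$.
\end{proposition}

\begin{proof}
We work on ${\mathcal X}^*$ in the frame \eqref{e5}. Set
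$$
h_\tau\,=\,(1-\tau)I+\tau H\, ,\ \ \theta_\tau\,=\,h^{-1}_\tau\partial h_\tau\, ,
\ \ F_\tau\,=\,\db\theta_\tau\, ,\ \ u_\tau\,=\,h^{-1}_\tau\dot{h}_\tau\, ,
$$
where $\partial$ and $\db$ are taken on the total space. Then
$$
m\,=\,\sqrt{-1}\int_f R\, ,\ \ \text{ where }\ \
R\,:=\,\int_0^1\tr(u_\tau F_\tau)\,d\tau\, .
$$
We have $\dot\theta_\tau\,=\,\partial u_\tau+[\theta_\tau,\,u_\tau]$. So the Bianchi
identity gives
$\partial\tr(u_\tau F_\tau)\,=\,\tr(\dot\theta_\tau\wedge F_\tau)$. On the other
hand,
$$
\frac{d}{d\tau}\tr(\theta_\tau\wedge\db\theta_\tau)\,=\,
2\tr(\dot\theta_\tau\wedge F_\tau)-\db\tr(\theta_\tau\wedge\dot\theta_\tau)\, .
$$
Integrate over $\tau$, and use \eqref{e7} and $\theta_0\,=\,0$. Writing
$\theta\,=\,\theta_1$, we obtain
\begin{equation}\label{e9}
2\,\partial m\,=\,\sqrt{-1}\int_f\tr(\theta\wedge\db\theta)\, .
\end{equation}

Now put $a\,:=\,\theta-{\mathcal A}$. Expanding,
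\begin{equation}\label{e10}
\tr(\theta\wedge\db\theta)\,=\,\tr({\mathcal A}\wedge\db{\mathcal A})
+\tr\big(a\wedge(\db a+2\,\db{\mathcal A})\big)-\db\tr({\mathcal A}\wedge a)\, .
\end{equation}
Here $a$ is the difference of the Chern connection of $H$ and $\widetilde\nabla$,
while $\db{\mathcal A}$ is the $(1,1)$--part of the curvature of
$\widetilde\nabla$. Both are restrictions of smooth
${\rm End}({\mathcal E})$--valued forms on $\mathcal X$. Hence the second term on
the right-hand side of \eqref{e10} is smooth on $\mathcal X$, and its integral
along the fibers is smooth on $\Delta$. The third term integrates to zero by
\eqref{e7}. The proposition now follows from \eqref{e9} and Lemma \ref{lem4}.
\end{proof}

\section{Specialization of trivial bundles}\label{sec4}

\begin{proposition}\label{prop2}
In the set-up of Section \ref{sec3.2}, assume that $\langle Q(t),\,\xi_t\rangle$ is
bounded near $t\,=\,0$. Then $E_0$ is trivial.
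\end{proposition}

\begin{proof}
By Proposition \ref{prop1}, the real function $m$ has bounded gradient on a
punctured disk. Hence $m\,\leq\, C$ there, for some constant $C$.

Take any Hermitian metric on $E_0$, and extend it to a $C^\infty$ Hermitian metric
$H'$ on $\mathcal E$. For small $t\,\neq\, 0$, properties (D1) and (D2) give
$$
{\mathcal D}\big(H\big\vert_{X_t},\,H'\big\vert_{X_t}\big)\,=\,
{\mathcal D}\big(I\big\vert_{X_t},\,H'\big\vert_{X_t}\big)-m(t)\,\geq\,-C\, .
$$
The left-hand side is continuous on $\Delta$ by \eqref{e4}, so the inequality
holds at $t\,=\,0$ as well. Since $C$ does not depend on $H'$, from (D3) we
conclude that $E_0$ is semistable. It was noted after \eqref{e5} that
$h^0(E_0)\,\geq\, r$. Therefore, $E_0$ is trivial by Lemma \ref{lem1}.
\end{proof}

\begin{theorem}\label{thm1}\mbox{}
\begin{enumerate}
\item For every $\rho\,\in\,{\mathcal R}(r)$, the subset
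$$
{\mathcal T}(\rho)\,:=\,\{X\,\in\,{\mathcal T}_g\ \mid\
(X,\,\rho)\,\in\,{\mathcal S}_g(r)\}
$$
is a closed analytic subset of ${\mathcal T}_g$.

\item The map
$$
{\mathcal S}_g(r)\,\longrightarrow\, T^*{\mathcal T}_g\times{\mathcal R}(r)\, ,\ \ \
(X,\,\rho)\,\longmapsto\,(X,\,Q(X,\rho),\,\rho)
$$
is proper.

\item For every $X\,\in\,{\mathcal T}_g$, the subset
$\{\rho\,\mid\,(X,\,\rho)\in{\mathcal S}_g(r)\}$ is a closed analytic subset of
${\mathcal R}(r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), restrict the family in Section \ref{sec2.2} to
$S\,=\,{\mathcal T}_g\times\{\rho\}$. By Lemma \ref{lem2}, it suffices to show that
$S^0$ is closed. Take a point in its closure. By the curve selection lemma, it is
$c(0)$ for a holomorphic map $c\,:\,\Delta\,\longrightarrow\, S$ with
$c(\Delta^*)\,\subset\, S^0$. Pull back the family by $c$. As $\rho$ is constant,
the relative connection is induced by a holomorphic connection on the total
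space. So $\langle Q(t),\,\xi_t\rangle\,=\,0$ by Lemma \ref{lem4}, and
$c(0)\,\in\, S^0$ by Proposition \ref{prop2}.

Statement (3) is proved in the same way with $S\,=\,\{X\}\times{\mathcal R}(r)$; in
this case $\xi_t\,=\,0$.

For (2), take $S\,=\,{\mathcal T}_g\times{\mathcal R}(r)$ and a sequence
$s_n\,\in\, S^0$ converging to $s\,\in\, S$ with $Q(s_n)$ bounded. We must show that
$s\,\in\, S^0$. Along the disk given by Lemma \ref{lem3}, both $Q(t)$ and $\xi_t$
are bounded near $0$. Hence Proposition \ref{prop2} applies again.
\end{proof}

Proposition \ref{prop2} also gives a statement in higher dimensions.

\begin{corollary}\label{cor1}
Let $f\,:\,{\mathcal Y}\,\longrightarrow\,\Delta$ be a smooth projective morphism
with connected fibers $Y_t$ of dimension at least two. Let $\mathcal E$ be a vector
bundle on $\mathcal Y$ admitting a holomorphic connection. If
${\mathcal E}\big\vert_{Y_t}$ is trivial for all $t\,\neq\, 0$, then
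${\mathcal E}\big\vert_{Y_0}$ is trivial.
\end{corollary}

\begin{proof}
Take a basis $\sigma_1,\,\ldots,\,\sigma_r$ of $f_*{\mathcal E}$ as in \eqref{e5}.
Choose a smooth complete intersection curve $X_0\,\subset\, Y_0$ of sufficiently
high degree, so that its genus is at least two and no nonzero section of
${\mathcal E}\big\vert_{Y_0}$ vanishes identically on it. The same equations cut
out a smooth family of curves near $t\,=\,0$. By Lemma \ref{lem4} and Proposition
\ref{prop2}, the bundle ${\mathcal E}\big\vert_{X_0}$ is trivial. The
$\sigma_i\big\vert_{X_0}$ are linearly independent, so they form a frame of it.
The divisor of $\sigma_1\wedge\cdots\wedge\sigma_r$ is a multiple of $Y_0$ that
does not meet $X_0$. Hence this divisor is zero.
\end{proof}

\section{Curves in complex parallelizable manifolds}\label{sec5}

Let $M\,=\,\Gamma\backslash G$ be as in the introduction, and let $\mathfrak g$ be
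the Lie algebra of $G$. Replacing $G$ by its universal cover, we assume that $G$
is simply connected. Then $\pi_1(M)\,=\,\Gamma$ and $\pi_2(M)\,=\,0$. So homotopy
classes of maps $\Sigma\,\longrightarrow\, M$ correspond to conjugacy classes of
homomorphisms $\Pi\,\longrightarrow\,\Gamma$. Fix such a homomorphism $\rho$.

\begin{definition}\label{def1}
For $X\,\in\,{\mathcal T}_g$, a holomorphic map $X\,\longrightarrow\, M$ is
\textit{of type $\rho$} if it lifts to a map $\Phi$ from the universal cover
$\widetilde X$ to $G$ with
\begin{equation}\label{e11}
\Phi(\gamma x)\,=\,\rho(\gamma)\Phi(x)\, ,\ \ \ \gamma\,\in\,\Pi\, .
\end{equation}
The set of all $X$ admitting such a map will be denoted by
${\mathcal T}_M(\rho)$.
\end{definition}

Areas will be measured with the Hermitian metric on $M$ given by a left invariant
Hermitian metric on $G$.

\begin{theorem}\label{thm2}
The subset ${\mathcal T}_M(\rho)\,\subset\,{\mathcal T}_g$ is closed analytic. For
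each $X\,\in\,{\mathcal T}_M(\rho)$, the holomorphic map of type $\rho$ is unique
up to translation. Locally on ${\mathcal T}_M(\rho)$, these maps can be chosen to
depend holomorphically on $X$.
\end{theorem}

\begin{proof}
If $\Phi_1$ and $\Phi_2$ satisfy \eqref{e11}, then $\Phi^{-1}_1\Phi_2$ descends to
a holomorphic map $X\,\longrightarrow\, G$. By Ado's theorem, there is a
holomorphic homomorphism
$$
\iota\,:\,G\,\longrightarrow\,{\rm GL}(r,{\mathbb C})
$$
with injective differential. As $\iota\circ(\Phi^{-1}_1\Phi_2)$ is constant, so is
$\Phi^{-1}_1\Phi_2$. This proves the uniqueness.

We regard $\mathfrak g$ as a subalgebra of $\mathfrak{gl}(r,{\mathbb C})$. If
$\Phi$ satisfies \eqref{e11}, then the columns of $\iota\circ\Phi$ trivialize
$E_{X,\iota\circ\rho}$. Hence
$$
{\mathcal T}_M(\rho)\,\subset\,{\mathcal T}(\iota\circ\rho)\, ,
$$
and the latter is closed analytic in ${\mathcal T}_g$ by Theorem \ref{thm1}(1).

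Choose a local holomorphic section $X\,\longmapsto\, x_X$ of
$\widetilde{\mathcal C}\,\longrightarrow\,{\mathcal T}_g$. For
$X\,\in\,{\mathcal T}(\iota\circ\rho)$, there is a unique
$(\iota\circ\rho)$--equivariant holomorphic map
$\Psi_X\,:\,\widetilde{X}\,\longrightarrow\,{\rm GL}(r,{\mathbb C})$ with
$\Psi_X(x_X)\,=\,{\rm Id}$. By Lemma \ref{lem2}, the form
$$
A_X\,:=\,\Psi^{-1}_Xd\Psi_X\,\in\,
H^0(X,\,K_X)\otimes\mathfrak{gl}(r,{\mathbb C})
$$
depends holomorphically on $X$. So the condition that $A_X$ takes values in
$\mathfrak g$ defines a closed analytic subset. On this subset, let
$\Phi_X\,:\,\widetilde{X}\,\longrightarrow\, G$ be the solution of
$$
\Phi^{-1}_Xd\Phi_X\,=\,A_X\, ,\ \ \ \Phi_X(x_X)\,=\,e\, .
$$
It depends holomorphically on $X$, and it satisfies \eqref{e11} if and only if
\begin{equation}\label{e12}
\Phi_X(\gamma x_X)\,=\,\rho(\gamma)\ \ \text{ for all }\ \gamma\,\in\,\Pi\, .
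\end{equation}
Conversely, if some $\Phi$ satisfies \eqref{e11}, then
$\Psi_X\,=\,\iota\circ(\Phi\cdot\Phi(x_X)^{-1})$. In that case $A_X$ takes values
in $\mathfrak g$, and $\Phi_X\,=\,\Phi\cdot\Phi(x_X)^{-1}$ satisfies \eqref{e12}.

Thus ${\mathcal T}_M(\rho)$ is locally cut out in ${\mathcal T}(\iota\circ\rho)$ by
holomorphic equations, and the $\Phi_X$ give the required family of maps.
\end{proof}

Theorem \ref{thm-i2} follows. Indeed, if $X_n\,\in\,{\mathcal T}_M(\rho)$ converges
to $X$, then $X\,\in\,{\mathcal T}_M(\rho)$. The maps given by $\Phi_{X_n}$ converge
smoothly to the map given by $\Phi_X$, in any local $C^\infty$ trivialization of
$\mathcal C$, and hence their areas converge.

\section{Pencils and limits of holomorphic systems}\label{sec6}

\subsection{A residue functional}\label{sec6.1}

Let $X\,\in\,{\mathcal T}_g$, and let $L$ be a base point free line bundle on $X$
with $h^0(L)\,=\,2$. Set $k\,=\,{\rm degree}(L)$, and fix a basis $x,\,y$ of
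$H^0(X,\,L)$. Consider the meromorphic function $u\,=\,x/y$ and the Wronskian
$$
w\,:=\,y\,dx-x\,dy\,=\,y^2du\,\in\, H^0(X,\,K_X\otimes L^2)\, .
$$
Define the linear functional
\begin{equation}\label{e13}
\ell\,:\,H^0(X,\,K_X\otimes L^2)\,\longrightarrow\,{\mathbb C}\, ,\ \ \
\psi\,\longmapsto\,\sum_{y(p)=0}\Res_p\frac{\psi}{xy}\, .
\end{equation}

\begin{lemma}\label{lem5}
We have $\ell(w)\,=\,-k$, and
\begin{equation}\label{e14}
{\rm kernel}(\ell)\,=\,\{q_0y^2-2q_1xy+q_2x^2\ \mid\
q_0,\,q_1,\,q_2\,\in\, H^0(X,\,K_X)\}\, .
\end{equation}
\end{lemma}

\begin{proof}
The first statement holds because $w/(xy)\,=\,du/u$.

For any line bundle $N$, the kernel of the multiplication map
$H^0(L)\otimes H^0(N)\,\longrightarrow\, H^0(N\otimes L)$ is
$H^0(N\otimes L^{-1})$, by the base point free pencil trick
\cite[Chapter III, \S~3]{ACGH}. For $N\,=\,K_X$, the image therefore has dimension
$2g-(g-k+1)\,=\,g+k-1$, so it is all of $H^0(K_X\otimes L)$. For
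$N\,=\,K_X\otimes L$, the image has dimension $2(g+k-1)-g\,=\,g+2k-2$. Since
$h^0(K_X\otimes L^2)\,=\,g+2k-1$, the right-hand side of \eqref{e14} is a
hyperplane.

For $\eta\,\in\, H^0(K_X\otimes L)$, we have $\ell(x\eta)\,=\,0$ by the residue
theorem. Also $\ell(y\eta)\,=\,0$, because $x$ and $y$ have no common zero. So the
nonzero functional $\ell$ vanishes on this hyperplane.
\end{proof}

\subsection{Construction of a degenerating family}\label{sec6.2}

Assume in addition that there is a nonzero section
$$
\beta\,\in\, H^0(X,\,K_X\otimes L^{-2})\, .
$$
Choose a coordinate disk $\{|z|<2\}\,\subset\, X$ on which none of $x$, $y$, $w$,
$\beta$ vanishes. Let $f\,:\,{\mathcal X}\,\longrightarrow\,\Delta$ be the Schiffer
variation of $X_0\,=\,X$ at its center. Thus $X_t$ is obtained by gluing a disk
with coordinate $z'$ to the fixed surface
$$
U\,:=\,X\setminus\{|z|\leq 1/2\}
$$
by the rule $z'\,=\,z+t/z$ near the circle $|z|\,=\,1$.

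Since $f_*K_f$ is locally free and commutes with base change, there are
$p_0,\,p_1,\,p_2\,\in\, H^0({\mathcal X},\,K_f)$ with
\begin{equation}\label{e15}
p_0\big\vert_{X}\,=\,\beta x^2\, ,\ \ \ p_1\big\vert_{X}\,=\,\beta xy\, ,\ \ \
p_2\big\vert_{X}\,=\,\beta y^2\, .
\end{equation}
Trivialize $L$ locally, and extend $x,\,y$ to local holomorphic functions
$\widetilde{x},\,\widetilde{y}$ on $\mathcal X$. By \eqref{e15}, the expression
$p_0\widetilde{y}^2-2p_1\widetilde{x}\widetilde{y}+p_2\widetilde{x}^2$ vanishes on
$X$, and so do its partial derivatives with respect to $\widetilde x$ and
$\widetilde y$. Consequently,
\begin{equation}\label{e16}
\psi\,:=\,\frac{p_0\widetilde{y}^2-2p_1\widetilde{x}\widetilde{y}
+p_2\widetilde{x}^2}{t}\bigg\vert_{X}
\end{equation}
is independent of the extensions $\widetilde{x},\,\widetilde{y}$. It is homogeneous
of degree two in $x,\,y$, so it defines an element of $H^0(X,\,K_X\otimes L^2)$.

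\begin{lemma}\label{lem6}
After multiplying $\beta$ by a nonzero constant, the forms $p_j$ can be chosen so
that $\psi\,=\,-w$.
\end{lemma}

\begin{proof}
We first show that $\ell(\psi)\,\neq\, 0$. The family contains $U\times\Delta$. Let
$\dot{p}_j$ be the derivative of $p_j$ at $t\,=\,0$ in this trivialization; it is a
holomorphic form on $U$. Over $U$ we have
$$
\frac{\psi}{xy}\,=\,u^{-1}\dot{p}_0-2\dot{p}_1+u\,\dot{p}_2\, ,
$$
and only the last term has poles at the zeros of $y$. On the glued disk, write
$p_2\,=\,\phi(z',\,t)\,dz'$. Then near $|z|\,=\,1$,
$$
\dot{p}_2\,=\,\frac{\partial\phi}{\partial t}(z,\,0)\,dz
+d\Big(\frac{\phi(z,\,0)}{z}\Big)\, .
$$
Applying the residue theorem outside the unit disk, and integrating by parts,
$$
\ell(\psi)\,=\,-\frac{1}{2\pi\sqrt{-1}}\oint_{|z|=1}u\,\dot{p}_2\,=\,
\frac{1}{2\pi\sqrt{-1}}\oint_{|z|=1}\frac{\phi(z,\,0)}{z}\,du\,=\,
\phi(0,\,0)\,u'(0)\, .
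$$
This is nonzero, because $p_2\big\vert_X\cdot du\,=\,\beta w$ does not vanish at
$z\,=\,0$.

Multiply $\beta$ and all the $p_j$ by a constant so that $\ell(\psi)\,=\,k$. Then
$\psi+w\,\in\,{\rm kernel}(\ell)$. Replacing $p_j$ by $p_j+tq_j$, where
$q_j\,\in\, H^0({\mathcal X},\,K_f)$, preserves \eqref{e15} and adds
$(q_0y^2-2q_1xy+q_2x^2)\big\vert_X$ to $\psi$. So the lemma follows from
\eqref{e14}.
\end{proof}

Fix $p_j$ as in Lemma \ref{lem6}, and set
\begin{equation}\label{e17}
P\,:=\,\begin{pmatrix}-p_1& p_0\\ -p_2& p_1\end{pmatrix}\, ,\ \ \ \
\nabla\,:=\,d+\frac{P}{t}\, ,
\end{equation}
where $d$ is the differential along the fibers. For $t\,\neq\, 0$, this is a
holomorphic system of trace zero on $X_t$. Regard $L$ as a sheaf on $\mathcal X$
supported on $X_0$, and consider the surjection
$$
\varpi\,:\,{\mathcal O}^{\oplus 2}_{\mathcal X}\,\longrightarrow\, L\, ,\ \ \
(a,\,b)\,\longmapsto\, ay-bx\, .
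$$
Its kernel $\mathcal E$ is a vector bundle of rank two. It is generated locally by
$t\,{\mathcal O}^{\oplus 2}_{\mathcal X}$ and the column vector
$\epsilon\,=\,(\widetilde{x},\,\widetilde{y})$. The restriction
$E_0\,=\,{\mathcal E}/t{\mathcal E}$ fits in an exact sequence
\begin{equation}\label{e18}
0\,\longrightarrow\, L\,=\,t\,{\mathcal O}^{\oplus 2}_{\mathcal X}/t{\mathcal E}
\,\longrightarrow\, E_0\,\longrightarrow\, L^{-1}\,\longrightarrow\, 0\, .
\end{equation}
Using \eqref{e18}, we regard $H^0(X,\,K_X\otimes L^2)$ as a subspace of
$H^0(X,\,{\rm End}(E_0)\otimes K_X)$.

\begin{proposition}\label{prop3}
The operator $\nabla$ in \eqref{e17} is a relative holomorphic
${\rm SL}(2,{\mathbb C})$--connection on $\mathcal E$ over the whole of $\Delta$.
Let $\nabla_0$ be its restriction to $E_0$. For any
$\omega\,\in\, H^0(X,\,K_X\otimes L^2)$, the monodromy $\rho$ of $\nabla_0+\omega$
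has the property that $(X,\,\rho)$ lies in the closure of ${\mathcal S}'_g$ but not
in ${\mathcal S}'_g$.
\end{proposition}

\begin{proof}
From \eqref{e15} we have $\varpi\circ P\,=\,0$, and $P\epsilon$ vanishes on $X_0$.
For a local section $s$ of ${\mathcal O}^{\oplus 2}_{\mathcal X}$, the first of
these shows that
$$
\nabla(ts)\,=\,t\,ds+Ps\,\in\,{\mathcal E}\otimes K_f\, .
$$
The second shows that $\nabla\epsilon\,=\,d\epsilon+P\epsilon/t$ is holomorphic.
By \eqref{e16} and Lemma \ref{lem6},
$$
\varpi(\nabla\epsilon)\,=\,w+\psi\,=\,0\, .
$$
Hence $\nabla({\mathcal E})\,\subset\,{\mathcal E}\otimes K_f$. The line bundle
$\det{\mathcal E}\,=\,t\,{\mathcal O}_{\mathcal X}$ is trivialized by $t$, and this
section is flat along the fibers because $\tr P\,=\,0$.

Next take $c\,\in\,\mathbb C$, and a matrix $P'$ formed as in \eqref{e17} from
arbitrary $q_0,\,q_1,\,q_2\,\in\, H^0({\mathcal X},\,K_f)$. The operator $cP+tP'$
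sends $t\,{\mathcal O}^{\oplus 2}_{\mathcal X}$ into $t{\mathcal E}\otimes K_f$, and
it sends $\epsilon$ to $t\,(cP\epsilon/t+P'\epsilon)$. So $\nabla+cP+tP'$ is again
a relative ${\rm SL}(2,{\mathbb C})$--connection on $\mathcal E$. Its restriction
to $E_0$ is $\nabla_0+\omega$, where
$$
\omega\,=\,-cw+(q_0y^2-2q_1xy+q_2x^2)\big\vert_X\, .
$$
By Lemma \ref{lem5}, every $\omega\,\in\, H^0(X,\,K_X\otimes L^2)$ is of this form.

The marking of $X$ extends to the family. Let $\rho_t$ be the monodromy of
$\nabla+cP+tP'$ on $X_t$, computed in a holomorphic frame of $\mathcal E$ along a
section of $f$. It depends holomorphically on $t\,\in\,\Delta$. For $t\,\neq\, 0$
the bundle $E_t$ is trivial, so $(X_t,\,\rho_t)\,\in\,{\mathcal S}'_g$. The bundle
$E_0$ is not trivial, because it contains the line bundle $L$ of positive degree.
\end{proof}

We note that for the family in \eqref{e17},
$$
Q(t)\,=\,\frac{2(p^2_1-p_0p_2)}{t^2}\,=\,\frac{2\beta w}{t}+O(1)\, .
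$$
So $\langle Q(t),\,\xi_t\rangle$ has a simple pole, and the boundedness hypothesis
in Proposition \ref{prop2} cannot be relaxed to allow one.

\subsection{The locus where properness fails}

\begin{theorem}\label{thm3}
A point $X\,\in\,{\mathcal T}_g$ lies in the image of
$\overline{{\mathcal S}'_g}\setminus{\mathcal S}'_g$ if and only if there is a line
bundle $L$ on $X$ with
\begin{equation}\label{e19}
h^0(L)\,\geq\, 2\ \ \text{ and }\ \ h^0(K_X\otimes L^{-2})\,\geq\, 1\, .
\end{equation}
For every $(X,\,\rho)\,\in\,\overline{{\mathcal S}'_g}\setminus{\mathcal S}'_g$, the
representation $\rho$ is irreducible.
\end{theorem}

\begin{proof}
Take $(X,\,\rho)\,\in\,\overline{{\mathcal S}'_g}\setminus{\mathcal S}'_g$, and set
$E\,=\,E_{X,\rho}$. By semicontinuity, $h^0(E)\,\geq\, 2$. So $E$ is not semistable
by Lemma \ref{lem1}, and it has a line subbundle $L$ of positive degree. The
quotient $L^{-1}$ has no nonzero section, and hence $h^0(L)\,\geq\, 2$. As
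${\rm degree}(L)\,\neq\, 0$, the connection does not preserve $L$. Its second
fundamental form is therefore a nonzero section of $K_X\otimes L^{-2}$. This
proves \eqref{e19}.

A flat line subbundle of $E$ would have degree zero. It would therefore map to
zero in $L^{-1}$, and so it would coincide with $L$, which is impossible. Hence
$\rho$ is irreducible.

Conversely, suppose that a line bundle satisfying \eqref{e19} exists, and take one,
$L$, of least degree. If $h^0(L)\,\geq\, 3$, or if $L$ has a base point, then
$L(-p)$ satisfies \eqref{e19} for some $p\,\in\, X$. So $h^0(L)\,=\,2$ and $L$ is
base point free. Now Proposition \ref{prop3} applies.
\end{proof}

By the base point free pencil trick, \eqref{e19} has a solution exactly when the
Petri condition fails for some pencil on $X$. This does not happen for a general
$X$ \cite{AC}.

\begin{corollary}\label{cor2}
The subset ${\mathcal S}'_g$ is closed if and only if $g\,=\,2$.
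\end{corollary}

\begin{proof}
Condition \eqref{e19} forces $2\,\leq\,{\rm degree}(L)\,\leq\, g-1$, which is
impossible for $g\,=\,2$. For $g\,\geq\, 3$, it is satisfied by the pencil $L$ of
degree two on a hyperelliptic Riemann surface, because there $K_X\,=\,L^{g-1}$.
\end{proof}

Let $L$ be a theta characteristic on $X$. The projective structures on $X$
correspond to the ${\rm SL}(2,{\mathbb C})$--connections on extensions of $L^{-1}$
by $L$ for which the second fundamental form of $L$ is an isomorphism, taken up to
isomorphism. Starting from one such connection, all of them are obtained by adding
elements of $H^0(X,\,K_X\otimes L^2)\,=\,H^0(X,\,K^2_X)$ (see \cite{Gu}). In this
way $L$ lifts the monodromy of every projective structure to
${\rm SL}(2,{\mathbb C})$.

\begin{corollary}\label{cor3}
Let $L$ be a base point free theta characteristic on $X$ with $h^0(L)\,=\,2$; for
example, the pencil of degree two on a hyperelliptic Riemann surface of genus
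three. Let $\rho$ be the monodromy, lifted using $L$, of any projective structure
on $X$. Then $(X,\,\rho)$ is a limit of points of ${\mathcal S}'_g$.
\end{corollary}

\begin{proof}
Here $K_X\otimes L^{-2}$ is trivial, so Proposition \ref{prop3} applies. The second
fundamental form of $L$ in \eqref{e18} for $\nabla_0$ is a nonzero section of this
trivial bundle, and hence it is an isomorphism. Therefore, the connections
$\nabla_0+\omega$ give all the projective structures on $X$.
\end{proof}

The set ${\mathcal T}_M(\rho)$ in Theorem \ref{thm2} can have positive dimension,
since a curve in $M$ can be composed with a ramified covering whose branch points
move (compare \cite{CDHL}). We do not know whether, for
${\rm SL}(2,{\mathbb C})$, this is the only way in which that can happen.

\begin{question}\label{qu}
Let $\Gamma\,\subset\,{\rm SL}(2,{\mathbb C})$ be a cocompact lattice, and let
$X\,\longrightarrow\, M\,=\,\Gamma\backslash{\rm SL}(2,{\mathbb C})$ be a
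generically injective holomorphic map of type $\rho$. Is $X$ an isolated point of
${\mathcal T}_M(\rho)$?
\end{question}

\end{document}
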